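# The sharp constant in the long-time curvature bound for three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bamler proved that a three-dimensional Ricci flow with sufficiently precise surgeries is eventually smooth and satisfies $|\mathrm{Rm}|\le C/t$, where $C$ depends on the flow. We prove that $|\sec|\le(\frac12+o(1))/t$ for every such flow. The constant $\frac12$ is optimal. We also prove that every two-dimensional collapsed limit is a hyperbolic orbifold of finite area. Finally, on every principal circle bundle over a surface of genus at least two, we construct an immortal Ricci flow with diameter of order $\sqrt t\log t$. This disproves the expected bound $O(\sqrt t)$ in the two Thurston geometries where it was open.

## 1. Introduction

Closed three-manifolds are assumed orientable. A Ricci flow is *immortal* if it is smooth and exists for all future time.

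### Previous results

Bamler [B1, B2] proved that a Ricci flow with surgery, with normalized initial conditions and sufficiently precise cutoff, has finitely many surgeries and satisfies $|\mathrm{Rm}|\le C/t$ for large $t$. The constant is not explicit and may depend on the flow. He also described the late time slices (Theorem B below).

The limiting geometry was known in the following cases.

- Perelman [P2] showed that the noncollapsed part becomes hyperbolic.
- Lott [L2] showed that, if $\operatorname{diam}=O(\sqrt t)$, the blowdowns of the universal cover converge to a homogeneous expanding soliton.
- Lott [L3] recently proved this diameter bound for manifolds of type $\mathbb R^3$, Nil and Sol. He raised the possibility that it holds for every locally homogeneous type. The remaining types are $\mathbb H^2\times\mathbb R$ and $\widetilde{\mathrm{SL}}_2$.
- Lott and Šešum [LS] treated flows with local torus symmetry and warped products. For warped products over higher genus surfaces, they showed that the thick part of the base becomes hyperbolic.

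Bamler [B2, Questions 1.6–1.9] asked whether the diameter bound holds on all geometric manifolds, and whether the bases of the Seifert pieces become hyperbolic. He also asked whether, asymptotically,
$$-\tfrac12\le t\sec\le\tfrac14,\qquad -\tfrac12\le t\,\mathrm{Ric}\le\tfrac16 .$$

### New results

**Theorem 1.** *Consider a Ricci flow with surgery as in* [B1, Theorem 1.1], *or any immortal Ricci flow on a closed three-manifold. For every $\varepsilon>0$ there is $T<\infty$ such that*
$$|\sec_{g(t)}|\le\Big(\frac12+\varepsilon\Big)\frac1t\qquad\text{everywhere, for all }t\ge T .$$
*Suppose that the geometric decomposition of a component of the late time slices has a piece of type $\mathbb H^2\times\mathbb R$ or $\widetilde{\mathrm{SL}}_2$. Then $t\min\sec_{g(t)}\to-\frac12$ on that component.*

**Theorem 2.** *Let $g(t)$ be an immortal Ricci flow on a closed three-manifold $M$. Suppose that $t_i\to\infty$ and that $(M,t_i^{-1}g(t_i),x_i)$ converges in the pointed Gromov–Hausdorff sense to a two-dimensional space $Y$. Then $Y$ is a complete orbifold of finite area and constant curvature $-\frac12$. On local covers, the metrics converge smoothly to the product of a surface of curvature $-\frac12$ with a line.*

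Neither theorem assumes a diameter bound or a symmetry. The next theorem shows that the diameter bound is false in general, and that blowdown limits need not be homogeneous.

**Theorem 3.** *Let $M$ be any principal circle bundle over a closed oriented surface of genus at least two. There are an $S^1$-invariant immortal Ricci flow on $M$, a point $x\in M$, and constants $c,C>0$ such that for all large $t$:*

*(a) $c\sqrt t\log t\le\operatorname{diam}(M,g(t))\le C\sqrt t\log t$;*

*(b) $\min\mathrm{Ric}_{g(t)}\le-(\frac12+c)/t$;*

*(c) the smallest eigenvalue of $t\,\mathrm{Ric}$ varies by at least $c$ on $B_{g(t)}(x,C\sqrt t)$. In particular, no blowdown limit of the universal cover, based at a lift of $x$, is homogeneous.*

Theorem 1 proves the lower sectional bound in Bamler's Question 1.9, and Theorem 3(b) disproves the lower Ricci bound. Theorem 2 shows that all subsequential limits in Question 1.8 are hyperbolic. Theorem 3(a) answers Questions 1.6 and 1.7 negatively. We do not prove the proposed upper bounds $\frac14$ and $\frac16$.

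## 2. Blowdown limits

By [B1], it suffices in Theorem 1 to treat an immortal flow on a closed connected manifold $M$. We use the following part of [B2, Corollary 1.2 and Theorem 1.4]. Lengths, areas and curvatures in (i)–(iv) refer to the rescaled metric $t^{-1}g(t)$.

**Theorem B (Bamler).** *We have $|\mathrm{Rm}_{g(t)}|\le C/t$. After passing to a finite cover when $M$ has type $\mathbb R^3$, Nil or Sol, one of the following holds.*

*(i) The rescaled metrics converge to a metric of curvature $-\frac14$.*

*(ii) The diameter tends to zero.*

*(iii) At late times $M$ is a torus bundle over a circle with fibers of diameter $o(1)$. The metric is $(1+o(1))$-bilipschitz to a locally $T^2$-invariant one.*

*(iv) There is $\bar a<\infty$, and for each $\mu>0$ there is $B<\infty$, with the following property. At every sufficiently late time there are a $(1+\mu)$-bilipschitz comparison metric and a decomposition of $M$ along incompressible tori into three kinds of pieces.*

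- ***Necks** have diameter greater than $\mu^{-1}$. Up to a double cover they are $T^2\times I$, with $T^2$-invariant comparison metric. The orbits are incompressible, with diameter less than $\mu$ and second fundamental form less than $B$.*
- ***Hyperbolic pieces** have diameter less than $B$. They are $o(1)$-close to truncations of fixed finite-volume manifolds of curvature $-\frac14$.*
- ***Seifert pieces** have diameter less than $B$, and fibers of diameter $o(1)$ and geodesic curvature at most $B$. The comparison metric submerses onto a base orbifold with curvature bounded by $B$ and area at least $1/B$. The total area of these bases is less than $\bar a$.*

*The hyperbolic and Seifert pieces are the components of the complement of the necks.*

Let $t_i\to\infty$, $x_i\in M$ and $g_i(t)=t_i^{-1}g(t_it)$. By Lott's compactness theorem [L1, §5], a subsequence converges to a Ricci flow on an étale groupoid, defined for $t\in(0,\infty)$. We call this a *blowdown limit*.

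Concretely, it is a Ricci flow on a three-manifold $U$, together with a closed pseudogroup of local maps that are isometries at all times. Locally it is the smooth limit of pullbacks of $g_i$ by exponential maps. At each time the orbit space $Y$ is complete and is the pointed Gromov–Hausdorff limit of $(M,g_i(t),x_i)$. Shi's estimates give
$$|\nabla^j\mathrm{Rm}|\le C_jt^{-1-j/2}.\tag{2.1}$$
The class of blowdown limits is invariant under parabolic rescaling and change of base point. By a diagonal argument it is sequentially compact.

We use three standard facts. For the first two see [F], [CFG] and [L2, §5]. For the third see [P2, §7].

**(G1)** The infinitesimal generators of the pseudogroup form a locally constant sheaf $\mathfrak g$ of nilpotent Lie algebras of time-independent Killing fields. If no nonzero local section vanishes at a point, then $Y$ is an orbifold of dimension $3-\dim\mathfrak g$.

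**(G2)** Suppose that $\mathfrak g\ne0$ and that the orbit of $p\in U$ has dimension $k$. Then $k\ge1$. For large $i$, a ball of fixed radius about a point of $(M,g_i(1))$ approximating $p$ lies in an open set diffeomorphic to a vector bundle over a closed $k$-dimensional infranilmanifold.

**(G3)** If $\mathfrak g=0$, the sequence is noncollapsed and the limit has constant curvature $-1/(4t)$.

**Lemma 2.1.** *If $\dim Y=2$, its area at time $t$ is at most $\bar at$. If $\dim Y=1$, then for every $r>0$ and all large $i$, the ball $B_{g_i(1)}(x_i,r)$ contains an incompressible torus. If the points $x_i$ lie in Seifert pieces for a fixed $\mu$, then $\dim Y=2$.*

*Proof.* By rescaling, we may work at $t=1$. We start with the last assertion.

By packing, a Seifert piece meets a bounded number of necks. So the boundary of its base has bounded length and geodesic curvature. After removing a small neighborhood of the boundary, of fixed width, area at least $1/(2B)$ remains. By the curvature bound, covering this remainder requires at least $c\rho^{-2}$ balls of small radius $\rho$. Hence $\dim Y\ge2$. The fibers shrink with bounded geodesic curvature, so the sequence collapses and $\dim Y=2$.

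Suppose that $\dim Y=1$. In case (iii), use a fiber. In case (iv), fix $\mu<r/10$. For large $i$ the point $x_i$ lies in neither a Seifert piece nor a hyperbolic piece. It therefore lies in a neck, and we use a nearby torus orbit.

Suppose that $\dim Y=2$. Then we are in case (iv). Let $Y'$ be a compact domain in the smooth part of $Y$. No hyperbolic piece stays at bounded distance from $x_i$. Necks are long and are $O(\mu)$-close to intervals. So, for $\mu$ small depending on $Y'$, they miss the region approximating a neighborhood of $Y'$.

This region therefore lies in the Seifert pieces. The corresponding parts of the bases have bounded curvature. They subconverge, with convergence of area, to a surface that is $(1+\mu)$-bilipschitz to $Y'$. Thus $\operatorname{area}Y'\le(1+\mu)^2\bar a$. Let $\mu\to0$ and exhaust $Y$. ∎

**Lemma 2.2.** *No nonzero local section $V$ of $\mathfrak g$ has a zero. Moreover, $|\nabla V|\le Ct^{-1/2}|V|$.*

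*Proof.* Suppose that $V(p)=0$. Then $V$ generates rotations about a geodesic through $p$. The map $\operatorname{ad}V$ is skew-symmetric on the 1-jets of Killing fields at $p$, and it is nilpotent on $\mathfrak g$. So $V$ is central.

It follows that the isotropy algebra at $p$ is $\mathbb RV$ and that every section of $\mathfrak g$ is tangent to the axis. By (G2), the orbit of $p$ has dimension one. Hence $\dim\mathfrak g=2$ and $\dim Y=1$. Again by (G2), a ball of fixed radius about the approximating points lies in an open set with cyclic fundamental group. This contradicts Lemma 2.1.

If the estimate fails, rescaling gives blowdown limits and sections with $|\nabla V_j(p_j)|=1$ and $V_j(p_j)\to0$ at time $1$. Pass to a limit based at $p_j$. By the Killing identity $\nabla^2V=\mathrm{Rm}*V$, the fields subconverge to a nonzero Killing field with a zero. Their local flows converge to elements of the limit pseudogroup. This contradicts the first assertion. ∎

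## 3. Limits with at least two symmetries

Suppose that $\dim\mathfrak g=2$. Then $\mathfrak g$ is abelian. Over the orbifold universal cover of $Y$, the flow develops to a complete flow on $\mathbb R\times\mathbb R^2$ of the form
$$g=\nu(x,t)^2dx^2+G_{ij}(x,t)\,dy^idy^j.\tag{3.1}$$
Cross terms can be removed at one time. They remain zero because the mixed Ricci components vanish, by the Codazzi equation.

If $\dim\mathfrak g=3$, the flow develops to a left-invariant flow on $\mathbb R^3$ or Nil. Both groups have a normal subgroup $\mathbb R^2$ with quotient $\mathbb R$, so the flow again has the form (3.1).

**Proposition 3.1.** *A complete Ricci flow of the form (3.1) on $(0,\infty)$ that satisfies (2.1) has $|\sec|\le1/(2t)$.*

*Proof.* Put $\partial_s=\nu^{-1}\partial_x$ and $\Gamma=\frac12G^{-1}dG$. The connection $\nabla=d+\Gamma$ on the trivial $\mathbb R^2$-bundle over the $(x,t)$-plane preserves $G$. Define
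$$A=\Gamma(\partial_s),\qquad W=\nabla_sA,\qquad H=\operatorname{tr}A,\qquad e=|A|^2 .$$
Here $A$ is the shape operator of the orbits. Both $A$ and $W$ are self-adjoint, and we use the Hilbert–Schmidt inner product. The curvature operator is block diagonal, with
$$\sec(\partial_s,v)=-\langle(W+A^2)v,v\rangle\quad(|v|=1),\qquad \sec(\text{orbit plane})=-\det A.\tag{3.2}$$
Riccati comparison on the complete line bounds $A$. So $A$ and all its $s$-derivatives are bounded on compact time intervals.

*Evolution equations.* The Ricci flow equations are
$$\partial_t\log\nu=H_s+e,\qquad \Gamma(\partial_t)=W+HA.$$
For $D=\partial_t-H\partial_s$, they give $[D,\partial_s]=-e\,\partial_s$ and $\Gamma(D)=W$. Since $d\Gamma=-2\Gamma\wedge\Gamma$, the curvature of $\nabla$ on $(D,\partial_s)$ is $-[W,A]$, and
$$\nabla_DA=\nabla_s^2A-eA,\qquad \nabla_DW=\nabla_s^2W-2\langle A,W\rangle A-2eW-[[W,A],A].\tag{3.3}$$

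For a self-adjoint endomorphism $N$, put
$$\alpha=\langle A,N\rangle,\qquad\beta=\langle W,N\rangle,\qquad Z(N)=2\beta+\alpha^2+e.$$
We claim that
$$Z(N)\le1/t\qquad\text{whenever }|N|\le1.\tag{3.4}$$
This strengthens the gradient estimate $e\le1/(2t)$ of [LS].

Fix a point. Since $Z$ is convex in $N$, its maximum $Z_*$ over the unit ball is attained at a unit $N$. At this maximum,
$$W+\alpha A=\lambda N\qquad\text{for some }\lambda\ge0.\tag{3.5}$$
Extend $N$ by parallel transport, first along the time slice and then along $D$. Write $\Box=D-\partial_s^2$, which is the heat operator of $g$ on invariant functions. At the chosen point, (3.3) gives
$$\Box e=-2e^2-2|W|^2,\qquad \Box\alpha^2=-2e\alpha^2-2\beta^2,$$
$$\Box\beta=-2\alpha\langle A,W\rangle-2e\beta-\langle[[W,A],A],N\rangle .$$
Therefore
$$\Box Z=-2|W+\alpha A|^2-2(\beta+e)^2-2\langle[[W,A],A],N\rangle .$$
By (3.5), the last inner product equals $\lambda|[N,A]|^2\ge0$. Also $|W+\alpha A|^2\ge(\beta+\alpha^2)^2$. Since $Z=(\beta+\alpha^2)+(\beta+e)$, we obtain
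$$\Box Z\le-Z^2$$
at that point. The smooth function $Z$ touches $Z_*$ from below there.

*Maximum principle.* Fix $0<t_0<t_1$, and let $x$ be arclength at time $t_0$. The function $\varphi=\sqrt{1+x^2}$ satisfies $|\Box\varphi|\le C$ on $[t_0,t_1]$. Suppose that
$$Z_*-\frac1{t-t_0}-\epsilon\big(\varphi+C(t-t_0)\big)$$
is positive somewhere. Since $Z_*$ is bounded, this function attains a positive maximum on $\mathbb R\times(t_0,t_1]$. At the maximum we get $0\le-Z^2+(t-t_0)^{-2}<0$, a contradiction. Letting $\epsilon\to0$ and $t_0\to0$ proves (3.4).

*Conclusion.* Take $N=\pm v\otimes v$ with $|v|=1$. Writing $A$ in an orthonormal basis containing $v$ shows that $\langle Av,v\rangle^2+|A|^2\ge2|Av|^2$. Hence (3.4) gives
$$|\langle Wv,v\rangle|+|Av|^2\le\frac1{2t}.$$
This bounds the first block in (3.2). It also bounds the squares of the eigenvalues of $A$, and hence $|\det A|$, by $1/(2t)$. ∎

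## 4. Limits with one symmetry

### The reduced equations

A metric with a nowhere vanishing Killing field $V$ has the local form $g=h+e^{2u}\eta^2$. Here $h$ is the quotient metric, $e^u=|V|$ and $\eta(V)=1$. Let $K$, $dv$ and $\Delta$ be the Gauss curvature, area form and Laplacian of $h$. Put $q=|\nabla u|^2$, and define $\omega$ by $e^ud\eta=\omega\,dv$.

With $e_0=V/|V|$, the Ricci tensor is given by
$$
\begin{aligned}
\mathrm{Ric}|_{\rm hor}&=(K-\tfrac12\omega^2)h-\nabla^2u-du\otimes du,\\
\mathrm{Ric}(e_0,e_0)&=\tfrac12\omega^2-\Delta u-q,\\
\mathrm{Ric}(e_0,\cdot)|_{\rm hor}&=\pm\tfrac12*(d\omega+2\omega\,du).
\end{aligned}\tag{4.1}
$$
Up to the Lie derivative along $\nabla u$, the Ricci flow is the following system (compare [L2, §4]):
$$
\begin{aligned}
\partial_th&=(\omega^2-2K)h+2\,du\otimes du,\\
\partial_tu&=\Delta u-\tfrac12\omega^2,\\
\partial_t\omega&=\Delta\omega+(2K+2\Delta u-2q-\tfrac32\omega^2)\,\omega .
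\end{aligned}\tag{4.2}
$$
The last equation is the expanded form of $\partial_t(d\eta)=\operatorname{div}(e^{-2u}\nabla(e^u\omega))\,dv$.

We have $|\nabla V|^2/|V|^2=2q+\frac12\omega^2$. Together with $\nabla^2V=\mathrm{Rm}*V$, this gives the following observation.

**(K)** Bounds on $|\nabla V|/|V|$ and on all $\nabla^j\mathrm{Rm}$ give bounds on $du$, $\omega$, $K$ and all their derivatives.

### Rigidity

**Proposition 4.1.** *In a blowdown limit with $\dim\mathfrak g=1$, we have $du=0$, $\omega=0$ and $K=-1/(2t)$.*

*Proof.* Pass to the orientation cover of $Y$ if necessary, doubling $\bar a$. The function $u$ is defined locally up to a time-independent constant. Thus $du$, $\partial_tu$ and $\omega^2$ are globally defined on $Y$. By Lemma 2.2 and (K), they and $K$ satisfy scale-invariant bounds with all derivatives.

Since $Y$ is complete and has finite area, a cutoff argument gives $\int\operatorname{div}X\,dv=0$ whenever $X$ and $\operatorname{div}X$ are bounded. This justifies every integration by parts below. It also shows that the Lie derivative omitted in (4.2) does not affect the evolution of integrals.

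Put $\tau=\log t$, and let a dot denote $d/d\tau$. Define
$$a=\frac{\operatorname{area}Y}{t}\le\bar a,\qquad a_0=-\int2K\,dv,\qquad E=\int q\,dv,\qquad Q=\int\omega^2dv .$$
These are bounded for $\tau\in\mathbb R$. The variation of $K\,dv$ is a divergence, so $a_0$ is constant. From (4.2),
$$\frac{dE}{dt}=\int\big(-2(\Delta u)^2+\omega^2\Delta u-q^2\big)dv.$$
Using $|\Delta u|\le C/t$ and Cauchy–Schwarz, we obtain the second of the relations
$$\dot a=-a+a_0+E+Q,\qquad \dot E\le CQ-E^2/\bar a .\tag{4.3}$$
The first follows by tracing the equation for $h$. For compact warped products, these relations appear in [LS].

**Step 1: an entropy and its minimizer.** We use Lott's version [L2] of the expander entropy of Feldman–Ilmanen–Ni [FIN].

Call $f$ *admissible* if it is bounded with all derivatives and $dm=e^{-f}dv$ is a probability measure. Put
$$S=2K-q-\tfrac12\omega^2,\qquad\mathcal F=\int(S+|\nabla f|^2)\,dm,\qquad \mathcal W=t\mathcal F-\int f\,dm+\log t .$$
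Let $\Theta$ be the infimum of $\mathcal W$ over admissible $f$ at a given time. Choose $\Lambda$ with $|tS|\le\Lambda$ at all times. Jensen's inequality gives
$$\mathcal W\ge t\mathcal F-\log a\ge-\Lambda-\log\bar a.\tag{4.4}$$

The constants $e^{-\Lambda/2}$ and $e^{\Lambda/2}$ are a subsolution and a supersolution of
$$-4t\Delta\varphi+tS\varphi+2\varphi\log\varphi=0.$$
Hence there is a solution between them. If $Y$ is noncompact, obtain it by solving on an exhaustion and passing to a limit. Elliptic estimates on local covers bound all its derivatives.

The density $e^{-f}=\varphi^2/\int\varphi^2dv$ is a critical point of $\mathcal W$. Since $\mathcal W$ is convex in the density, it is a minimizer. It satisfies
$$e^{-f}\ge e^{-2\Lambda}/(\bar at).\tag{4.5}$$
Using the minimizing measure at one time as a competitor at another shows that $\Theta$ is locally Lipschitz.

**Step 2: monotonicity.** Fix a time at which $\Theta$ is differentiable. Let $f$ be the minimizer, and put $\hat f=f+u$. In this step we work with the unmodified three-dimensional flow, whose scalar curvature is denoted by $R$.

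The measure $dm$ is $e^{-\hat f}dv_g$ per unit of the flow parameter of $V$. By (4.1) and integration by parts,
$$\mathcal F=\int(R+|\nabla\hat f|^2)\,dm.$$
Extend $f$ to an admissible family which, at the chosen time, satisfies
$$\partial_t\hat f=-\Delta_g\hat f+|\nabla\hat f|^2-R .$$
This is compatible with the normalization, because it says that $\partial_tdm=\operatorname{div}(e^{-f}\nabla\hat f)\,dv$.

Perelman's formula [P1, §1] gives
$$\frac{d\mathcal F}{dt}=2\int|\mathrm{Ric}+\nabla_g^2\hat f|^2dm .$$
Indeed, his identity holds pointwise up to a term $\operatorname{div}_g(e^{-\hat f}X)\,dv_g$. Here $X$ is invariant and bounded with all derivatives. This term descends to a divergence on $Y$ and integrates to zero.

Let $\sigma$ be the horizontal trace of $\mathrm{Ric}+\nabla_g^2\hat f$. By (4.1), $\sigma=S-\frac12\omega^2+\Delta f$. Put $\Omega=\frac12\int\omega^2dm$. Then $\int\sigma\,dm=\mathcal F-\Omega$, so
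$$\frac{d\mathcal F}{dt}\ge\int\sigma^2dm\ge(\mathcal F-\Omega)^2 .$$
Since $\partial_tdv=-\operatorname{tr}_{\rm hor}\mathrm{Ric}\,dv$, we also have
$$-\frac d{dt}\int f\,dm=\int\big(\langle\nabla f,\nabla\hat f\rangle+\operatorname{tr}_{\rm hor}\mathrm{Ric}\big)dm=\int\sigma\,dm=\mathcal F-\Omega .$$

Along our family, $\mathcal W$ touches $\Theta$ from above at the chosen time. Their derivatives therefore agree. Hence, for almost every $\tau$,
$$\dot\Theta\ge(t\mathcal F-t\Omega+1)^2+t\Omega .\tag{4.6}$$
By (4.5), $t\Omega\ge cQ$ for a constant $c>0$.

**Step 3: the limit $\tau\to-\infty$.** By (4.4), the right side of (4.6) is integrable on $(-\infty,0]$. So $Q$ is integrable there. There are also times $\tau_j\to-\infty$ along which the minimizers satisfy $t\mathcal F\to-1$.

By (4.3), the bounded function $E-C\int_{-\infty}^\tau Q$ is nonincreasing on $(-\infty,0]$, and $E^2$ is integrable there. Thus $E\to0$ as $\tau\to-\infty$. Since $a$ is bounded, (4.3) also gives
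$$a(\tau)-a_0=\int_{-\infty}^\tau e^{s-\tau}(E+Q)(s)\,ds.\tag{4.7}$$
The right side tends to zero as $\tau\to-\infty$. Apply (4.4) at the times $\tau_j$ and use the monotonicity of $\Theta$. We conclude that $a_0>0$ and
$$\Theta\ge-1-\log a_0\qquad\text{at all times}.\tag{4.8}$$

**Step 4: equality.** Put $b=a_0+E+\frac12Q=-\int S\,dv$. Testing with a constant $f$ gives
$$\Theta\le-\frac ba-\log a\le-1-\log b.$$
Comparison with (4.8) forces $E=Q=0$ at all times. Then $a=a_0$ by (4.7), and the constant function is a minimizer. Its Euler–Lagrange equation says that $S=2K$ is spatially constant. Therefore $2K=-a_0/(ta)=-1/t$. ∎

## 5. Proofs of Theorems 1 and 2

Theorem 2 follows from (G1), Lemmas 2.1 and 2.2, and Proposition 4.1.

By Lemma 2.2, every blowdown limit has $\dim\mathfrak g\le3$. By (G3) and Propositions 3.1 and 4.1, it satisfies $|\sec|\le1/(2t)$.

If the estimate in Theorem 1 failed, there would be times $t_i\to\infty$ and planes at points $x_i$ with $t_i|\sec|>\frac12+\varepsilon$. Convergence on local covers is smooth. So the resulting blowdown limit would violate this bound at $t=1$, a contradiction.

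Now suppose that $M$ has a piece of type $\mathbb H^2\times\mathbb R$ or $\widetilde{\mathrm{SL}}_2$. Then case (iv) of Theorem B holds. Fix a small $\mu$. At every late time there is a Seifert piece, since otherwise all pieces of the geometric decomposition of $M$ would be hyperbolic.

Given any sequence $t_i\to\infty$, choose $x_i$ in a Seifert piece. By Lemma 2.1 and Proposition 4.1, every subsequential limit has a plane of curvature $-\frac12$ at time $1$. Together with the estimate already proved, this gives $t\min\sec\to-\frac12$. ∎

## 6. Proof of Theorem 3

We make the fibers slightly longer on one side of a very short separating geodesic in the base. The gradient of the fiber length makes this geodesic shrink, relative to the scale $\sqrt t$. It shrinks so quickly that the fiber lengths on the two sides never equalize. A similar interaction between maps and collars is studied for the Teichmüller harmonic map flow in [RT].

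We choose small constants in the order $\delta$, $\epsilon$, $\ell_0$, each sufficiently small in terms of the preceding ones. In §§6.1–6.4, the constants $C$ are independent of all three.

### 6.1. Initial data

Give the base $\Sigma$ a metric $h_0$ of curvature $-\frac12$ with a separating simple closed geodesic $\gamma$ of length $\ell_0$. Denote its sides by $\Sigma_\pm$, and let $r$ be the signed distance to $\gamma$.

Fix a smooth odd function $\chi$ with $0\le\chi'\le1$ and $\chi=\pi/2$ on $[2,\infty)$. Put $u_0=\delta\sin\chi(r)$. For small $\ell_0$ this function is smooth, and
$$|\nabla u_0|^2\le\delta^2-u_0^2 .$$
Let $\eta$ be a constant multiple of a connection form on $M$ with constant curvature. Take the multiple so small that $h_0+e^{2u_0}\eta^2$ has $|\omega|\le\epsilon$. All derivatives of the curvature of this metric have universal bounds.

Start the Ricci flow from this metric at $t=1$. A shift of time does not affect the theorem. Remove the Lie derivative along $\nabla u$ as in (4.2), divide the metric by $t$, and put $\tau=\log t$. From now on $h,K,q,\omega$ and the three-dimensional curvatures refer to this normalized metric. The function $u$ is not rescaled.

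With $\Box=\partial_\tau-\Delta$, the equations are
$$
\begin{aligned}
\dot h&=-(2K+1-\omega^2)h+2\,du\otimes du,\qquad \Box u=-\tfrac12\omega^2,\\
\Box\omega&=(\tfrac12+2K+2\Delta u-2q-\tfrac32\omega^2)\,\omega .
\end{aligned}\tag{6.1}
$$
In this gauge, a fixed point of the original flow projects to a trajectory of $\nabla u$.

### 6.2. Global estimates

Put $w=\delta^2-u^2$ and $P=2K+1-q$.

**Lemma 6.1.** *The flow is immortal. The quantities $du$, $\omega$, $K$ and all their derivatives have universal bounds. Moreover,*
$$|\omega|\le\epsilon e^{-\tau/4},\qquad |u|\le\delta+C\epsilon,\qquad q\le w+C\epsilon,$$
$$P\ge-\delta^2e^{-\tau}-C\epsilon,\qquad P+2q\le2w+C\epsilon .$$

*Proof.* Work on the maximal interval on which
$$|\sec|<1,\qquad q<\delta,\qquad |2K+1|<\delta,\qquad|\omega|<\delta.\tag{6.2}$$
Shi's estimates with initial derivative bounds [MT, Theorem 3.29], together with (K), give the universal derivative bounds on this interval.

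Interpolation gives $|\nabla^2u|\le C\delta^{1/4}$. The coefficient of $\omega$ in its equation is therefore at most $-\frac14$, so $|\omega|\le\epsilon e^{-\tau/4}$. Interpolating again, $|\nabla\omega|^2\le C\epsilon e^{-\tau/4}$.

Write $\mathcal E$ for any term bounded in absolute value by $C\epsilon e^{-\tau/4}$. Then $\omega^2$ and its first two derivatives are of this form. From (6.1) we get $\Box u=\mathcal E$, and so $|u|\le\delta+C\epsilon$. We also get
$$
\begin{aligned}
\Box w&=2q+\mathcal E,\\
\Box q&=q-2q^2-2|\nabla^2u|^2+\mathcal E,\\
\Box P&=P^2-P+q^2+2(\Delta u)^2+\mathcal E .
\end{aligned}\tag{6.3}
$$
When $\omega=0$, the last two are the normalized forms of List's identities [Li]; see [LS, (2.15)–(2.16)]. The additional terms are bounded multiples of $\omega^2$, $\nabla\omega^2$ and $\Delta\omega^2$.

Initially $q\le w$, and $\Box(q-w)\le\mathcal E$. The maximum principle gives $q\le w+C\epsilon$.

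Initially $P=-q\ge-\delta^2$, and $\Box P\ge-P-C\epsilon$. This gives the lower bound for $P$.

The function $F=P+2q-2w$ is initially nonpositive. Wherever $F$ exceeds a suitable multiple of $\epsilon$, we have $0<P<1$. At such points, $(\Delta u)^2\le2|\nabla^2u|^2$ gives
$$\Box F\le P^2-P-2q+\mathcal E\le\mathcal E.$$
Hence $F\le C\epsilon$.

These bounds give $q+|2K+1|\le C\delta^2$. By (4.1) they also give $|\sec|\le\frac12+C\delta^{1/4}$. All inequalities in (6.2) are thus strictly improved. They persist, and the flow exists for all time. ∎

In particular, $-1\le K\le-\frac14$ and
$$q+|2K+1|+|\dot h|\le C\big(\max(w,0)+\delta^2e^{-\tau}+\epsilon\big)\le C\delta^2 .\tag{6.4}$$

### 6.3. A barrier on the collar

Let $\gamma_\tau$ be the closed $h(\tau)$-geodesic homotopic to $\gamma$. By negative curvature it is unique, simple, and depends smoothly on $\tau$. Let $\ell(\tau)$ be its length and $\Sigma_\pm(\tau)$ its sides.

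On the universal cover, let $\phi$ generate the stabilizer of a lift of $\gamma_\tau$. Let $r$ be the signed distance to this lift, and put
$$d(p)=\operatorname{dist}(p,\phi p).$$
The function $d$ is smooth, convex and $\phi$-invariant. By the Margulis lemma, there is a universal $d_0\in(0,1]$ such that $\{d\le d_0\}/\langle\phi\rangle$ embeds in $\Sigma$. We call its image the *collar*.

**Lemma 6.2.** *We have $d\le\ell\cosh r$. On the collar,*
$$d\ge\ell\cosh\frac{|r|-1}2\ \ \text{if }|r|\ge1,\qquad|\nabla\log d|\le1,\qquad\Delta\log d\ge\frac16 .$$

*Proof.* Both bounds on $d$ follow from Jacobi field comparison in Fermi coordinates. For the lower bound, note that the segment from $p$ to $\phi p$ stays at distance at least $|r(p)|-1$ from the axis.

Let $\theta$ be the angle between the differential of $\phi$ and parallel transport along this segment. The unit field $\nabla r$ is $\phi$-invariant and $|\nabla^2r|\le1$. Hence $|\theta|\le d$. The first variation formula gives
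$$|\nabla d|^2=2-2\cos\theta\le d^2.$$

Since $K\le-\frac14$, the index form of a normal field on the segment with end values $b_0,b_1$ is at least
$$\frac{(b_0^2+b_1^2)\cosh(d/2)-2b_0b_1}{2\sinh(d/2)} .$$
Apply the second variation formula and sum over an orthonormal basis at $p$. In this sum, $\sum b_0^2=\sum b_1^2=1$ and $\sum b_0b_1=\cos\theta$. Thus
$$\Delta d\ge\tanh\frac d4+\frac{|\nabla d|^2}{2\sinh(d/2)} .$$
For $d\le1$ we have $\tanh(d/4)\ge0.24\,d$ and $d/(2\sinh(d/2))\ge1-d^2/24$. Therefore $\Delta\log d\ge0.24-\frac1{24}>\frac16$. ∎

Let $[0,\tau_*)$ be the maximal interval on which
$$\ell<\epsilon,\qquad\int_0^\tau\ell^{\,k}\,ds<\epsilon,\qquad\text{where }k=\tfrac1{12}.\tag{6.5}$$
Put $y=\log(d/\ell)$. By (6.4), $|\dot y|\le C\delta^2$. Lemma 6.2 then gives
$$\Box e^{-ky}=ke^{-ky}\big(-\dot y+\Delta y-k|\nabla y|^2\big)\ge0$$
on the collar.

Fix a nonincreasing cutoff $\zeta$, equal to $1$ on $[0,d_0/2]$ and to $0$ near $d_0$. Put $\psi=\zeta(d)e^{-ky}$ on the collar, and extend it by zero. Where $d\ge d_0/2$, the function $\psi$ is $\ell^k$ times a fixed nonincreasing function of $d$. Since $\Delta d\ge0$, and $|\nabla d|$, $|\dot d|$ and $|\dot\ell/\ell|$ are bounded, we obtain
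$$\Box\psi\ge-C\ell^k\qquad\text{on all of }\Sigma.$$

Consider $\delta\mp u-2\delta\psi$ on $\Sigma_\pm(\tau)$. It is initially nonpositive, because $\psi\ge(\cosh2)^{-k}\ge\frac12$ where $|r|\le2$. It is at most $C\epsilon$ on $\gamma_\tau$, where $\psi=1$. The maximum principle and (6.5) give
$$\delta\mp u\le2\delta\psi+C\epsilon\qquad\text{on }\Sigma_\pm(\tau),\quad\tau<\tau_* .\tag{6.6}$$

Choose a universal $r_0>1$ with $\cosh((r_0-1)/2)^{-k}\le\frac18$. For small $\epsilon$, the tube $\{|r|\le r_0\}$ lies in the collar. Lemma 6.2 and (6.6) then give
$$u\ge\delta/2\ \text{ on }\{r=r_0\},\qquad u\le-\delta/2\ \text{ on }\{r=-r_0\}.\tag{6.7}$$

### 6.4. The geodesic shrinks exponentially

**Lemma 6.3.** *There are $\sigma,\tau_1>0$, depending only on $\delta$, with the following property. If $\epsilon$ is sufficiently small in terms of $\delta$, then $P\ge4\sigma$ on $\gamma_\tau$ for $\tau_1\le\tau<\tau_*$.*

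*Proof.* Otherwise, for a fixed $\delta$, there is a sequence of such flows with $\epsilon_j\to0$, times $\tau_j\to\infty$ before the respective $\tau_*$, and points $p_j\in\gamma_{\tau_j}$ with $\limsup P(p_j,\tau_j)\le0$.

Lift to the universal covers of the bases, which have infinite injectivity radius. Translate $\tau_j$ to $0$. By Lemma 6.1, a subsequence converges smoothly on the time interval $[-1,0]$. By Lemma 6.1 and (6.3), the limit satisfies
$$P\ge0,\qquad P(p_\infty,0)=0,\qquad\Box P\ge-P+q^2 .$$
The strong maximum principle gives $P\equiv0$, and hence $q\equiv0$. But by (6.7), $u$ varies by at least $\delta$ on the closed ball of radius $r_0$ about $p_\infty$. This is a contradiction. ∎

Let $u_T$ be the tangential derivative of $u$ along $\gamma_\tau$. It vanishes somewhere, so $|u_T|\le C\ell$. For $\tau_1\le\tau<\tau_*$, equation (6.1) gives
$$\dot\ell=-\frac12\int_{\gamma_\tau}(P+q-2u_T^2-\omega^2)\le(-2\sigma+C\epsilon^2)\ell\le-\sigma\ell .\tag{6.8}$$
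At all times $|\dot\ell|\le\ell$. Hence
$$\ell(\tau)\le\ell_0e^{(1+\sigma)\tau_1}e^{-\sigma\tau}.\tag{6.9}$$
Choose $\ell_0$ so small that (6.9) implies both inequalities in (6.5) with $\epsilon/2$ in place of $\epsilon$. Then $\tau_*=\infty$.

### 6.5. Conclusion

**Proof of (a).** The tube $\{|r|\le\log(d_0/\ell)\}$ lies in the embedded collar. By (6.9),
$$\operatorname{diam}(\Sigma,h)\ge\sigma\tau-O(1).$$

For the upper bound, (6.4) shows that every closed geodesic has length at least $ce^{-\tau}$. The thin part of $\Sigma$ consists of boundedly many collars. By Lemma 6.2, each has diameter $O(1+\tau)$. The area of $\Sigma$ is bounded by Gauss–Bonnet, so the thick part is covered by boundedly many unit balls. Thus $\operatorname{diam}(\Sigma,h)=O(1+\tau)$.

The fibers of $g(t)$ have bounded length because $u$ is bounded. Therefore
$$\operatorname{diam}(M,g(t))=\sqrt t\,\operatorname{diam}(\Sigma,h)+O(1),$$
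which proves (a).

**Proof of (b).** Restrict $u$ to a complete unit-speed geodesic normal to $\gamma_\tau$. By (6.7), $u'\ge\delta/(2r_0)$ at some $r_1\in[-r_0,r_0]$. Since $|u|\le2\delta$, we have $u'\le\delta/(4r_0)$ somewhere in $[r_1-16r_0,r_1]$. So $u''\ge\delta/(64r_0^2)$ at some point within distance $17r_0$ of $\gamma_\tau$.

By (4.1) and (6.4), the normalized Ricci curvature there, in the direction of the geodesic, is at most
$$-\frac12+C\delta^2-\frac{\delta}{64r_0^2}\le-\frac12-c_1,\qquad c_1=\frac\delta{128r_0^2}.\tag{6.10}$$

**Proof of (c).** Take $y_0$ large in terms of $\delta$, and require $\epsilon e^{y_0+1}<d_0/2$. Then the unit ball about any point with $y=y_0$ lies in the collar, and $y\ge y_0-1$ on it. By (6.4) and (6.6), on this ball
$$q+|2K+1|+|\dot h|\le\xi,\qquad \xi:=C\big(e^{-ky_0}+e^{-\tau}+\epsilon\big).$$
We can make $\xi$ as small as we wish in terms of $\delta$, by taking $y_0$ large, $\epsilon$ small, and $\tau\ge\tau_2$ for a large $\tau_2\ge\tau_1$. This has two consequences on $\{y=y_0\}$.

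First, interpolation gives $|\nabla^2u|\le C\xi^{1/4}$ and $|\nabla\omega|\le C\epsilon^{1/2}$. So (4.1) gives
$$\mathrm{Ric}\ge-\tfrac12-\tfrac12c_1.\tag{6.11}$$

Second, the geodesic loop defining $d$ lies in the unit ball, so $|\partial_\tau\log d|\le C\xi$. By (6.8), along any trajectory of $\nabla u$,
$$\frac{dy}{d\tau}\ge\sigma-C\xi-\xi^{1/2}>0\qquad\text{when }y=y_0 .$$
Thus, after time $\tau_2$, no trajectory can enter $N_\tau=\{y\le y_0\}$ from outside.

Label the trajectories by their initial points in $\Sigma$. Let $O_\pm$ be the set of those that lie in $\Sigma_\pm(\tau)\setminus N_\tau$ at some time $\tau\ge\tau_2$. Both sets are open and nonempty. They are disjoint, since changing sides would require entering $N_\tau$. As $\Sigma$ is connected, some trajectory belongs to neither set. It remains in $N_\tau$ for all $\tau\ge\tau_2$.

This trajectory corresponds to a fixed point $x$ of the original Ricci flow. By Lemma 6.2, the sets $N_\tau$ have uniformly bounded diameter. So $B_{g(t)}(x,C\sqrt t)$ contains both a point satisfying (6.10) and a point satisfying (6.11). This proves (c). ∎
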